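\documentclass[fontsize=10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{choice}{Choice}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Vorticity blow-up for the unforced 2D incompressible non-homogeneous Euler equations from smooth data}
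\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth solutions of the 2D incompressible non-homogeneous Euler equations can become singular in finite time, with no source terms and no boundary. Every non-constant smooth density bounded away from zero admits an $H^\infty$ velocity for which the vorticity blows up. Every nonzero $H^\infty$ velocity admits such a density, equal to $1$ outside a small disc. In particular, blow-up occurs for compactly supported perturbations of the state of rest, and also for perturbations that are arbitrarily small in any given Sobolev norm.
\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Physical model}

An ideal incompressible planar fluid with density $\rho$, velocity $u$ and pressure $P$ obeys
\begin{equation}\label{eq:euler}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad
\partial_tu+u\cdot\nabla u=-\frac{\nabla P}{\rho},\qquad
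\nabla\cdot u=0\qquad\text{in }[0,T)\times\R^2 .
\end{equation}
The vorticity $\omega=\curl u$ is not conserved along trajectories: it is produced at the rate $\rho^{-2}\nabla\rho\times\nabla P$.

We call a density \emph{regular} if it is smooth, bounded together with each of its derivatives, and has positive infimum. We write $H^\infty_\sigma$ for the divergence-free fields in $H^\infty=\bigcap_mH^m(\R^2)$. A \emph{smooth solution} has regular initial density and $u,\nabla P\in C^\infty([0,T);H^\infty)$.

\subsection{Context}

For constant density, smooth solutions are global by Wolibner's theorem \cite{Wo}. For variable density, local well-posedness is known \cite{Ma,Da,DF}, as are lower bounds for the lifespan and continuation criteria \cite{DF,BLMN,Fa}. To our knowledge, the only known singularity is that of C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM2}. It requires sources in both the mass and the momentum equation, of class $C^0_tC^{1,\alpha}_x$ with $\alpha<\sqrt{4/3}-1$, and it is obtained from their Boussinesq solution \cite{CLM1}.

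These works belong to the layer cascade method of C\'ordoba and Mart\'inez-Zoroa \cite{CM1,CM2}, which has since advanced quickly for other equations.
\begin{itemize}
\item Alp\"oge and Buckmaster \cite{AB} obtained blow-up for the Boussinesq system with smooth forces.
\item OpenAI \cite{OAI} obtained blow-up for the unforced 3D Euler equations from smooth data; see the exposition \cite{Zh1}, and \cite{ABC} for the periodic case. The unforced porous media equation was treated in \cite{Zh2,Dai}.
\item Chen, Hou and Xiang \cite{CHX} obtained blow-up for the unforced Boussinesq system on $\mathbb T^2$. Shao, Wei and Zhang extended this to $\R^2$ with an arbitrary prescribed velocity \cite[Theorem 1.4]{SWZ}, and to axisymmetric Euler flows with swirl \cite[Theorem 1.1]{SWZ}. For the two Boussinesq results we rely on the account in \cite{SWZ}.
\end{itemize}
None of these results covers \eqref{eq:euler}. Here there is no gravity, and its role has to be played by the acceleration of the fluid, which is itself an unknown.

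\subsection{Main result}

We say that $(\rho_0,u_0)$ \emph{blows up at time} $T_*<\infty$ if the smooth solution of \eqref{eq:euler} with these data exists on $[0,T_*)$ and, along some particle trajectory $x(t)$,
\begin{equation}\label{eq:blow}
\int_0^{T_*}|\omega(t,x(t))|\,dt=\int_0^{T_*}|\nabla\rho(t,x(t))|\,dt=\infty .
\end{equation}

\begin{thm}\label{thm:main}~
\begin{enumerate}
\item For every non-constant regular density $\rho_0$ there is $u_0\in H^\infty_\sigma$ such that $(\rho_0,u_0)$ blows up in finite time.
\item Let $u_0\in H^\infty_\sigma$ be nonzero, $\alpha\in(0,1)$ and $\varepsilon>0$. There is a regular density $\rho_0$, with $\rho_0-1$ supported in a disc of radius $\varepsilon$ and $\|\rho_0-1\|_{C^\alpha}<\varepsilon$, such that $(\rho_0,u_0)$ blows up at a time $T_*<\varepsilon$.
\end{enumerate}
\end{thm}

\begin{rem}
Both hypotheses are necessary, since the solution is global if $\rho_0$ is constant or $u_0=0$. Thus a regular density gives global solutions for all velocities in $H^\infty_\sigma$ if and only if it is constant. In point 2, $C^\alpha$ cannot be replaced by $C^{1,\alpha}$, by the local theory of \cite{DF}.
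\end{rem}

\begin{rem}
Point 2 gives blow-up with $\rho_0-1,\,u_0\in C_c^\infty$. Point 1 and the symmetry $(\rho,u)(t)\mapsto(\rho,\lambda u)(\lambda t)$ give, for every $k$, blow-up with $\|\rho_0-1\|_{H^k}+\|u_0\|_{H^k}$ arbitrarily small.
\end{rem}

\begin{rem}
The force vanishes, so these singularities are unscreened in the sense of \cite[Definition 1]{CLM2}. This answers Question 3 of that paper.
\end{rem}

We make no claim about stability or rates. The following also remains open.
\begin{question}
Can the velocity in point 1 be taken compactly supported?
\end{question}

\subsection{Functional spaces and notation}

We write $v^\perp=(-v_2,v_1)$, $v\times w=v^\perp\cdot w$, $(\nabla v)_{ik}=\partial_kv_i$ and
\[
\{f,g\}=\nabla f\times\nabla g=\curl(f\nabla g).
\]
Repeated indices are summed, and dots are time derivatives. We set $\Q=\nabla\Delta^{-1}\dv$ and $\mathbb P=1-\Q$. The operators $\nabla\Delta^{-1}$ and $\nabla^\perp\Delta^{-1}$ map $\cH^m:=H^m\cap\dot H^{-1}$ boundedly into $H^{m+1}$. On an interval $[0,T]$ we use
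\[
\cX^m=C^4_tH^{m+1}\ \ (\text{with norm }\|\cdot\|_m),\qquad
\cY^m=C^4_t\cH^m\times C^2_t\cH^m\times\cH^m .
\]
Each layer is added with a large parameter $\ell$, to which we always associate
\begin{equation}\label{eq:scales}
\delta=e^{-\ell^3},\qquad h=e^{-\ell^6}.
\end{equation}
The constants $c,C>0$, and those in $O(\cdot)$, do not depend on $\ell$. The symbol $\cO(z)$ denotes a quantity bounded by $e^{C\ell^2}|z|$.

\section{Heuristics and outline of the proof}

Let $X(t,y)$ be the Lagrangian flow of a solution, and put $F=\nabla X$ and $\tau=Fe$ for a unit vector $e$. A layer is a displacement $hAs(t)\tau\,\varphi(e^\perp\cdot y/h)$ localized near one particle. It adds the shear $As\,\tau\otimes e^\perp$ to $F$. Its amplitude solves a short-wave equation, in the spirit of \cite{LH}:
\[
(|\tau|^2\dot s)^{\cdot}=qs,\qquad q=(e\cdot\nabla_y\log\rho)(\ddot X\cdot\tau).
\]
The case $q>0$ is the Rayleigh--Taylor instability. The vorticity of the layer is proportional to $|\tau|^2\dot s$.

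A large layer creates a large density gradient, but usually also a shear that suppresses the instability. We therefore choose $e$ so that the vorticity of the layer has an almost double zero. On a short time window the shear is then an explicit cubic polynomial in time, and a much finer layer is amplified enormously. For one particular size of $A$, the vorticity of the finer layer again has an almost double zero. The configuration thus reproduces itself, on a window as short as we need.

Three ingredients come from earlier work.
\begin{itemize}
\item Each stage is made into an exact solution by a two-point problem in time, which is coercive under a one-sided bound for $\nabla^2P$. A profile $\varphi$ with almost nonnegative derivative preserves that bound. This is the key idea of \cite{OAI}, where the hierarchy of means and oscillations also appears. The coercivity goes back to \cite{Br}.
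\item Starting a new layer when the vorticity of the previous one returns to zero is the mechanism of \cite{CHX}, as described in \cite{SWZ}.
\item The Lagrangian form of the layers, and the prescription of the velocity through $\dot X(0)=u_0(X(0))$ with $X(0)$ free, appear in \cite{SWZ}.
\end{itemize}
The self-reproducing double zero gives so much separation between scales that finite expansions in Sobolev spaces suffice, and no Gevrey estimates are needed. To prescribe the density, we add one preliminary layer that exploits the Orr mechanism. No result from the papers above is used in the proofs.

Section~\ref{sec:bvp} solves the two-point problem and Section~\ref{sec:layer} adds one layer. Section~\ref{sec:dyn} closes the induction and Section~\ref{sec:first} starts it. Section~\ref{sec:proof} passes to the limit.

\section{The Lagrangian boundary value problem}\label{sec:bvp}

\subsection{Exact flows}

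Fix a regular density $\varrho(y)$. We treat two settings at once.
\begin{itemize}
\item[(D)] \emph{Prescribed density.} Elements of $\cX^m$, and first components of elements of $\cY^m$, vanish at $t=0$. Third components are omitted throughout.
\item[(V)] \emph{Prescribed velocity.} A field $u_0\in H^\infty_\sigma$ is fixed.
\end{itemize}
A \emph{flow} is a map $X$ with $X-\id\in\bigcap_m\cX^m$. We put $F=\nabla X$, $J=\det F$, $d=\varrho(\dot X-u_0(X))|_{t=0}$ and
\[
\cE(X)=\big(\{X_1,X_2\}-1,\ \{\varrho\ddot X_i,X_i\},\ \{d_i,X_i(0)\}\big).
\]
Each component is the curl of an $L^2$ field. For $m\ge2$, $\cE$ is a smooth map $\id+\cX^m\to\cY^m$, and its derivatives are bounded by polynomials in $\|X-\id\|_m$. A flow is \emph{exact} if $\cE(X)=0$.

\begin{lem}\label{lem:exact}
If $X$ is exact, then $\rho=\varrho\circ X^{-1}$ and $u=\dot X\circ X^{-1}$ form a smooth solution of \eqref{eq:euler}, with $\rho(0)=\varrho$ in (D) and $u(0)=u_0$ in (V). For every $v\in H^\infty_\sigma$ (with $v=u_0$ in (V)) there is an exact flow on a short interval with $X(0)=\id$ and $\dot X(0)=v$. Smooth solutions are unique.
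\end{lem}

\begin{proof}
The map $X(t)$ is proper with Jacobian $1$, hence a diffeomorphism. The second equation reads $\curl(\rho(\partial_tu+u\cdot\nabla u))=0$. The third says that $\rho(0)(u(0)-u_0)$ is an $L^2$ gradient. Testing with $u(0)-u_0$ gives $u(0)=u_0$.

The rest is the argument of \cite{EM}. Differentiating the first equation twice gives
\[
\{\ddot X_1,X_2\}+\{X_1,\ddot X_2\}=-2\{\dot X_1,\dot X_2\},\qquad\{\varrho\ddot X_i,X_i\}=0 .
\]
In Eulerian variables, the left side is $a\mapsto(\dv a,\curl(\rho a))$, an isomorphism $H^{m+1}\to\cH^m\times\cH^m$. So near any area-preserving diffeomorphism this is a smooth ODE in $H^{m+1}$, $m\ge2$. This gives existence in $H^3$, uniqueness and smoothness in time. The solution depends smoothly on a simultaneous translation of $\varrho$ and $v$, so it belongs to $H^\infty$.
\end{proof}

\subsection{Linear estimates}

For a flow with $J\neq0$ define
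\[
H=-F^{-T}(\nabla(\varrho\ddot X))^T,\qquad
B=\big(\varrho\,\nabla u_0(X)+F^{-T}(\nabla d)^T\big)\big|_{t=0},\qquad
K(X)=\sup_{t,\,y,\,|v|=1}v\cdot Hv .
\]
For exact flows, $H=\nabla^2P\circ X$. The linearization of $\cE$ is
\begin{equation}\label{eq:lin}
D\cE(X)\eta=\Big(\dv(\adj(F)\eta),\ \curl F^T(\varrho\ddot\eta+H\eta),\ \curl F^T(\varrho\dot\eta-B\eta)|_{t=0}\Big).
\end{equation}
Fix $K_0\ge3$; in (V) assume also $K_0\ge1+\|\varrho\|_\infty\|\nabla u_0\|_\infty$. A flow is \emph{admissible} if $|J-1|+|\dot J|\le\frac12$, $K(X)\le K_0$ and, in (V), $|B|\le K_0$. The time $T_0\in(0,1)$ is taken small, depending only on $\varrho$ and $K_0$.

Given $\Lambda\ge2$, we call a number \emph{moderate} if it is at most $\Lambda^C$. Here $C$ may depend only on $\varrho,u_0,K_0$, on the exponents in the hypotheses and on the number of derivatives involved. Let $\mathsf T_p$ be translation by $p\in\R^2$ in $y$. A linear operator $\mathcal A$ is \emph{moderate} if $p\mapsto\mathsf T_p\mathcal A\mathsf T_{-p}$ is smooth in operator norm, with moderate derivatives of every order $\ge0$. Examples are bounded Fourier multipliers and multiplication by functions with moderate derivatives.

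Sums and products of moderate operators are moderate, and so is an inverse of moderate norm. A moderate operator stays moderate when the same number of $y$-derivatives is added to both spaces. This follows by differentiating $\mathsf T_p\mathcal Af=(\mathsf T_p\mathcal A\mathsf T_{-p})\mathsf T_pf$.

\begin{prop}\label{prop:lin}
Let $X$ be admissible on $[0,T]$, with $\Lambda^{-1}\le T\le T_0$ and $\|X-\id\|_m\le\Lambda^{C_m}$ for all $m$. Then $D\cE(X)$ has a right inverse $\cR$ that is moderate from $\cY^m$ to $\cX^m$ for every $m\ge2$.
\end{prop}

\begin{proof}
Given $(f_1,f_2,f_3)$, we look for $\eta=J^{-1}F(\nabla\Delta^{-1}f_1+z)$ with $\dv z=0$ and $z(T)=0$. In (D) we also require $z(0)=0$. The first equation then holds. Move the terms containing $f_1$ to the right and invert the curl. We are left with
\begin{equation}\label{eq:red}
\mathbb PF^T(\varrho\ddot\eta+H\eta)=\mathbf f,\qquad
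\mathbb PF^T(\varrho\dot\eta-B\eta)|_{t=0}=\mathbf f_0,\qquad \eta=J^{-1}Fz,
\end{equation}
with divergence-free data. It suffices to solve this by a moderate operator $C^2_tL^2\times L^2\to C^4_tL^2$.

Test with a divergence-free $\tilde z\in H^1_tL^2$ that has the same endpoint conditions, and put $\tilde\eta=J^{-1}F\tilde z$. The weak form is
\[
\iint\big(\varrho\dot\eta\cdot(J\tilde\eta)^{\cdot}-J\tilde\eta\cdot H\eta\big)+\int J\tilde\eta\cdot B\eta\Big|_{t=0}
=-\iint\mathbf f\cdot\tilde z-\int\mathbf f_0\cdot\tilde z(0).
\]
Since $\eta(T)=0$, we have $\|\eta(t)\|_{L^2}^2\le T\|\dot\eta\|^2_{L^2_tL^2}$. For $\tilde z=z$ the left side is therefore at least
\[
\big(\tfrac12\inf\varrho-CK_0T\big)\|\dot\eta\|_{L^2_tL^2}^2\ge\tfrac14\inf\varrho\,\|\dot\eta\|_{L^2_tL^2}^2 .
\]
Only the upper bound on $H$ was used here. As $z=\adj(F)\eta$, the Lax--Milgram theorem gives a moderate solution operator into $H^1_tL^2$.

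The operator $\mathbb P\varrho J^{-1}F^TF$ is coercive on divergence-free fields, with moderate inverse. So the first equation of \eqref{eq:red} expresses $\ddot z$ through $z,\dot z,\mathbf f$, by moderate operators of class $C^2$ in time. Hence $z\in C^4_tL^2$, moderately. In (V), the second equation is the natural boundary condition of the weak form.
\end{proof}

\subsection{The fixed-point argument}

\begin{prop}\label{prop:corr}
There are constants $C^*$ and $C_m^*$, depending only on $\varrho,u_0,K_0$, with the following property. Let $Y$ be admissible on $[0,T]$, with $\Lambda^{-1}\le T\le T_0$. Suppose $\|Y-\id\|_m\le\Lambda^{3m+1}$ for all $m$, and $\|\cE(Y)\|_{\cY^2}\le\Lambda^{-C^*}$. Then there is an exact flow $X$ with
\[
\|X-Y\|_2\le\Lambda^{C^*}\|\cE(Y)\|_{\cY^2},\qquad \|X-\id\|_m\le\Lambda^{C_m^*}\quad\text{for all }m.
\]
\end{prop}

\begin{proof}
Let $\Psi(f)=\cE(Y+\cR f)$ for $f\in\cY^2$, with $\cR$ the right inverse at $Y$. Then $D\Psi(0)=I$, and $D^2\Psi$ is moderate on the unit ball. So $\|D\Psi-I\|\le\frac12$ on a ball of radius $\Lambda^{-C}$. If $C^*$ is large, the contraction $f\mapsto f-\Psi(f)$ has a unique fixed point there, with $\|f\|\le2\|\cE(Y)\|$. Put $X=Y+\cR f$.

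The map $\Psi_p=\mathsf T_p\Psi\mathsf T_{-p}$ is obtained by translating $\varrho$, $u_0$, $Y-\id$ and conjugating $\cR$. It is therefore jointly smooth in $(p,f)$, with moderate derivatives. Its unique zero in the ball is $\mathsf T_pf$, and $\|(D\Psi_p)^{-1}\|\le2$. By the implicit function theorem, $p\mapsto\mathsf T_pf$ is smooth with moderate derivatives. So $f$ is moderate in every $\cY^m$, and $X-\id$ in every $\cX^m$.
\end{proof}

\section{Adding a layer}\label{sec:layer}

In this section and the next, a sequence $(C_m)$ is fixed, $\ell$ is large, and $X$ is an exact flow on $[0,T]$ with
\begin{equation}\label{eq:H}
\delta\le T\le T_0,\qquad K(X)\le K_0-1,\qquad\|X-\id\|_m\le e^{C_m\ell^2}\quad\text{for all }m.
\end{equation}
Thresholds for $\ell$ are uniform over such flows.

\subsection{The amplitude equation}

For a vector $e\neq0$ put
\[
g=\nabla\log\varrho,\qquad a=\ddot X,\qquad \tau=Fe,\qquad q=(g\cdot e)(a\cdot\tau),\qquad G=-(g\cdot e)\,\tau\times a .
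\]
An \emph{amplitude} is a nonzero solution of
\begin{equation}\label{eq:amp}
(|\tau|^2\dot s)^{\cdot}=qs,\qquad s(0)=0\ \text{ in (D)},\qquad\dot s(0)=0\ \text{ in (V)}.
\end{equation}
We set $\Gamma=2\dot s\,\tau\times\dot\tau+sG$. The quantities $|\tau|^2,q,G,\Gamma$ are homogeneous of degree two in $e$, so \eqref{eq:amp} depends only on the direction of $e$.

Differentiating $\varrho a=-\nabla P\circ X$ along $e$ gives $H\tau=-\varrho(\ddot\tau+(g\cdot e)a)$. Hence, for any function $s(t)$ and $Z=s\tau$,
\begin{equation}\label{eq:Z}
\varrho\ddot Z+HZ=\frac{\varrho}{|\tau|^2}\Big[\big((|\tau|^2\dot s)^{\cdot}-qs\big)\tau+\Gamma\tau^\perp\Big].
\end{equation}
In (V) we have $\dot\tau=\nabla u_0(X)\tau$ at $t=0$. With $\hat\tau=\tau/|\tau|$ and $w=|\tau|s$, problem \eqref{eq:amp} becomes
\[
\ddot w=Vw,\qquad V=|\partial_t\hat\tau|^2-\varrho^{-1}\hat\tau\cdot H\hat\tau ,
\]
with $w(0)=0$ in (D) and $\dot w(0)=\beta w(0)$ in (V), where $\beta=\hat\tau\cdot\nabla u_0(X)\hat\tau|_{t=0}$.

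Both $V$ and $\beta$ are at least $-K_1$, where $K_1=K_0/\inf\varrho$. The ratio $r=\dot w/w$ obeys $\dot r\ge-K_1-r^2$. It starts from $+\infty$ or from $\beta$. As $T_0$ is small, after fixing the sign of $s$ we get
\begin{equation}\label{eq:mono}
w>0\ \text{ and }\ \dot w/w\ge-K_1-1\ \text{ on }(0,T],\qquad w(t')\le2w(t)\ \text{ for }t'\le t .
\end{equation}

Now let $|e|=1$. Then $|\tau|^{\pm1}=\cO(1)$, because $\det F=1$. Normalize the amplitude at $y=0$ by $s(T)=1$, and call $w_0$ the corresponding $w$. For $t_1\in[\delta,T]$ define the weight
\[
E(t)=w_0(\max\{t,t_1\}).
\]
Then $w_0\le2E$, $E=\cO(1)$, and $E(t')\le2E(t)$ for $t'\le t$. Interpolation on $I=[0,\max\{t,t_1\}]$ gives, for any function $w$,
\begin{equation}\label{eq:interp}
|\dot w(t)|\le C\big(\delta^{-1}\sup_I|w|+\sup_I|\ddot w|\big).
\end{equation}
In particular, $w_0$ and its first four derivatives are $\cO(\delta^{-1}E)$.

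\begin{lem}\label{lem:ode}
For $|y|\le\delta^9$, the problem
\[
\ddot w-Vw=\phi,\qquad w(T)=0,\qquad w(0)=0\ \text{ in (D)},\qquad\dot w(0)-\beta w(0)=\psi\ \text{ in (V)}
\]
has a unique solution. Suppose that $\phi,\dot\phi,\ddot\phi$ and their $y$-derivatives up to order $m$ are bounded by $ME(t)$, and those of $\psi$ by $ME(0)$. Then $\partial_t^j\partial_y^\alpha w=\cO(\delta^{-1}ME)$ for $j\le4$ and $|\alpha|\le m$.
\end{lem}

\begin{proof}
At $y=0$ the unique solution is
\[
w(t)=-w_0(t)\int_t^T\frac{1}{w_0(t')^2}\Big(w_0(0)\psi+\int_0^{t'}w_0\phi\Big)dt' .
\]
By \eqref{eq:mono}, the bracket is at most $CMw_0(t')E(t')$. Also $w_0(t)E(t')/w_0(t')\le2E(t)$ for $t'\ge t$. So $|w|\le CME$. For $|y|\le\delta^9$, the coefficients $V,\beta$ differ from their values at $y=0$ by $\cO(\delta^9)$, and a Neumann series gives the same bound. Differentiating the problem in $y$ gives $\partial^\alpha_yw=\cO(ME)$. The equation and \eqref{eq:interp} bound the time derivatives.
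\end{proof}

\subsection{Construction of the layer}

\begin{prop}\label{prop:layer}
Let $k\ge2$, and let $\ell$ be large depending also on $k$. Let $|e|=1$ and $|A|\le\delta^{-5}$, and suppose that $A\Gamma\ge-\delta$ on $[0,T]$ at $y=0$. Then there is an exact flow $X^+$ on $[0,T]$ such that:
\begin{enumerate}
\item $\|X^+-\id\|_m\le e^{C_m^*\ell^6}$ for all $m$, and $K(X^+)\le K(X)+C\delta$.
\item At $y=0$, both $F^+-F-As\,\tau\otimes e^\perp$ and $a^+-a$ have norm at most $h^{1/2}$ in $C^2([0,T])$. Everywhere, $|X^+-X|\le h^{1/2}$ and $|F^+|\le\delta^{-7}$.
\item If $t_1\in[\delta,T]$ and $w_0(t_1)\le h^{k+2}$, then $\|X^+-X\|_{C^4([0,t_1];H^{k+1})}\le h$.
\end{enumerate}
\end{prop}

\begin{proof}
An integer $L$, depending on $k$, is fixed in Step 4. Exponents in $\delta^{-C}$ may depend on $L$ and on the number of derivatives. By \eqref{eq:scales}, any such factor is smaller than any fixed power of $h^{-1}$ once $\ell$ is large. The construction does not depend on $t_1$.

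\emph{Step 1: the leading term.} For $|y|\le\delta^9$ write $w=w_0+\tilde w$. Here $\tilde w$ is given by Lemma~\ref{lem:ode} with $\phi=(V-V|_{y=0})w_0$ and $\psi=(\beta-\beta|_{y=0})w_0(0)$. This extends the amplitude $s$ to the disc. The field $Z=s\tau$ is $\cO(1)$, and its derivatives are $\cO(\delta^{-2}E)$. Consequently, on the disc,
\begin{equation}\label{eq:sign}
A\Gamma\ge-2\delta,\qquad A\Gamma=\cO(\delta^{-7}).
\end{equation}
Let $0\le\chi\le1$ be a rescaled bump supported in $|y|<\delta^9$, with $\chi(0)=1$. Let $\varphi(\theta)$ be $2\pi$-periodic with mean zero and
\[
\varphi'(0)=1,\qquad-\delta^9\le\varphi'\le1,\qquad|\varphi^{(j)}|\le\delta^{-C_j}.
\]
For $\varphi'$ one can take a bump of width $\delta^9$ minus its mean, normalized at $0$. Put $Z_1=A\chi Z\varphi(\theta)$.

\emph{Step 2: the higher orders.} Insert $X+\sum_{j=1}^{L+1}h^jZ_j(t,y,\theta)$ in $\cE$, replacing $\nabla$ by $\nabla_y+h^{-1}e^\perp\partial_\theta$. The bracket becomes
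\[
\{f_1,f_2\}+h^{-1}(\partial_ef_1\,\partial_\theta f_2-\partial_\theta f_1\,\partial_ef_2).
\]
The resulting expression $\mathcal G(h)$ is smooth in $h\in[0,1]$. Its Taylor coefficient of order $j$ is
\[
\partial_\theta\mathsf LZ_{j+1}+D\cE(X)Z_j+\cN_j ,
\]
where $Z_0=0$, $\cN_0=0$ and
\[
\mathsf LZ=\big(\tau\times Z,\ -\tau\cdot(\varrho\ddot Z+HZ),\ -\varrho\,\tau\cdot(\dot Z-\nabla u_0(X)Z)|_{t=0}\big).
\]
The term $\cN_j$ is a sum of products of at least two derivatives of the $Z_i$, with coefficients independent of $\theta$. In each product the indices add up to $j$ or $j+1$. In the second case there is exactly one $\theta$-derivative.

Write $\langle f\rangle$ for the mean in $\theta$, and $f^\circ=f-\langle f\rangle$. We use three facts.
\begin{itemize}
\item $\langle\mathcal G(h)\rangle$ is the ordinary curl of an $L^2$ field. Hence it takes values in $\cY^m$, and so does $\langle\cN_j\rangle$.
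\item $\cN_1$ is a multiple of $\varphi\varphi'$, so $\langle\cN_1\rangle=0$.
\item For $j\ge2$, $Z_j$ enters $\cN_j$ only in bilinear terms with $Z_1$. As $\langle Z_1\rangle=0$, the mean $\langle\cN_j\rangle$ does not depend on $\langle Z_j\rangle$.
\end{itemize}
We have $\mathsf LZ_1=0$ by \eqref{eq:amp} and \eqref{eq:Z}. For $j=1,\dots,L$ define successively
\[
\langle Z_j\rangle=-\cR\langle\cN_j\rangle,\qquad
\mathsf LZ_{j+1}^\circ=-\partial_\theta^{-1}\big(D\cE(X)Z_j^\circ+\cN_j^\circ\big),
\]
and set $\langle Z_{L+1}\rangle=0$. Here $\cR$ comes from Proposition~\ref{prop:lin} with $\Lambda=\delta^{-1}$, and $\partial_\theta^{-1}$ is the primitive with mean zero. In the second equation, the first component determines the normal part of $Z^\circ_{j+1}$. The tangential part $w\hat\tau$ is then given by Lemma~\ref{lem:ode}. In (D), all $Z_j$ vanish at $t=0$.

Every term that depends on $\theta$ contains a factor $Z_i^\circ$. By induction, $\|\langle Z_j\rangle\|_m\le\delta^{-C}$, and $Z_j^\circ$ is supported in $|y|\le\delta^9$. Moreover, all $(y,\theta)$-derivatives of $\partial_t^iZ_j^\circ$, $i\le4$, are bounded by $\delta^{-C}E(t)$.

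Let $X^\sharp$ be the flow obtained by setting $\theta=e^\perp\cdot y/h$. The Taylor coefficients of $\mathcal G$ vanish up to order $L$, so
\begin{equation}\label{eq:res}
\|\cE(X^\sharp)\|_{\cY^2}\le h^{L-2},\qquad\|X^\sharp-\id\|_m\le\delta^{-C}h^{-m}.
\end{equation}
For the $\dot H^{-1}$ part of the first bound, note that $\cE(X^\sharp)$ and $\langle\mathcal G\rangle$ both lie in $\dot H^{-1}$. Their difference is supported in the unit disc, so it has integral zero. Its $\dot H^{-1}$ norm is then controlled by its $L^2$ norm.

\emph{Step 3: the pressure Hessian.} Let $Y$ be any flow with $\|Y-X^\sharp\|_2\le h^2$. Put $\Theta=A\chi\varphi'$ and $\hat F=F+\Theta Z\otimes e^\perp$. Then $\det\hat F=1$ and $\hat F^T\tau^\perp=e^\perp$. Up to errors $h\delta^{-C}$, we have $\nabla Y=\hat F$ in $C^4_tL^\infty$ and, by \eqref{eq:Z},
\[
\nabla(\varrho\ddot Y)=-H\hat F+\Theta(\varrho\ddot Z+HZ)\otimes e^\perp
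=-\big(H-\varrho\,\Theta\Gamma\,\hat\tau^\perp\otimes\hat\tau^\perp\big)\hat F .
\]
By \eqref{eq:sign} and $-\delta^9\le\varphi'\le1$, we have $\Theta\Gamma\ge-2\delta$. Hence $K(Y)\le K(X)+C\delta$. In (V), $\dot Z=\nabla u_0(X)Z$ at $t=0$, so the field $d$ associated with $Y$ satisfies $|\nabla d|\le h\delta^{-C}$. Therefore $Y$ is admissible. It also satisfies point 2.

\emph{Step 4: truncation and correction.} Let $Y-\id$ be the Fourier truncation of $X^\sharp-\id$ to frequencies at most $h^{-2}$. Then $\|Y-\id\|_m\le h^{-3m-1}$ for \emph{all} $m$. For fixed $m$ and $j$, \eqref{eq:res} gives
\[
\|Y-X^\sharp\|_m\le h^{2j}\|X^\sharp-\id\|_{m+j}\le h^{j-m-1}.
\]
Taking $j$ large, we see that $Y$ is admissible, $\|Y-X^\sharp\|_k\le h^3$ and $\|\cE(Y)\|_{\cY^2}\le h^{L-3}$.

Proposition~\ref{prop:corr} with $\Lambda=h^{-1}$ gives an exact flow $X^+$ with the first bound of point 1 and $\|X^+-Y\|_2\le h^{L-3-C^*}$. The bound for $\|X^+-Y\|_{2k}$ does not depend on $L$. By interpolation we can fix $L$ so that $\|X^+-X^\sharp\|_k\le h^2$. Step 3 then applies to $X^+$ and gives points 1 and 2.

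Finally, $\langle Z_1\rangle=0$ and $E=w_0(t_1)$ on $[0,t_1]$. So the norm in point 3 is at most $\delta^{-C}(h^2+h^{-k}w_0(t_1))\le h$.
\end{proof}

\section{Dynamics of the layers}\label{sec:dyn}

In this section all functions are evaluated at $y=0$. Primes denote derivatives in a rescaled time $\sigma\in[0,1]$, and
\[
S(\sigma)=\sigma^2-\tfrac13\sigma^3 .
\]

\subsection{A model Riccati equation}

\begin{lem}\label{lem:model}
There are $\mu\in(0,1]$, $\sigma_*\in(\frac12,1)$ and a solution $N_*$ of
\begin{equation}\label{eq:model}
SN'=\mu+S'N-N^2\qquad\text{on }(0,1]
\end{equation}
with the following properties. We have $0<N_*'\le C$ on $(0,1)$ and $N_*\ge S'$, with equality at $\sigma_*$. The function $q_*=\mu-SS''$ satisfies $q_*(\sigma_*)=0<q_*'(\sigma_*)$.
\end{lem}

\begin{proof}
For $\mu>0$, let $N_-<0<N_+$ be the roots of the right side of \eqref{eq:model}. Then $N_+(0)=\sqrt\mu$ and $0<N_+'\le2$ on $[0,1)$. The solution that starts from $N_+$ at $\sigma=1/j$ stays in $[\sqrt\mu,N_+]$. The gap $D=N_+-N$ obeys $D'\le2-\sqrt\mu D/S$. So $D\le2S/\sqrt\mu$ and $0\le N'\le C$. As $j\to\infty$, a subsequence converges to a solution $N_\mu$ with the same bounds. Its gap cannot vanish in $(0,1)$, because $D'=N_+'>0$ at a zero. Hence $N_\mu'>0$ there.

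The bounded difference $z=N_\mu-N_{\tilde\mu}$ solves $Sz'=\mu-\tilde\mu-(N_\mu+N_{\tilde\mu}-S')z$. The bracket is bounded below by a positive constant near $0$, and $\int_0d\sigma/S=\infty$. This gives $|z|\le C|\mu-\tilde\mu|$ near $0$, and then on $[0,1]$ by Gr\"onwall's inequality. So $N_\mu$ is continuous in $\mu$.

The function $Q=N_\mu-S'$ has $Q(0)=\sqrt\mu$ and satisfies
\begin{equation}\label{eq:Q}
SQ'=q_*-N_\mu Q,\qquad(SQ)'=q_*-Q^2 .
\end{equation}
If $\mu>1$, then $Q>0$, since $S'\le1$. If $\mu<\int_0^1SS''$, then $Q(1)<0$. So for some $\mu\in(0,1]$ we have $\min Q=0$, attained at some $\sigma_*>0$. By \eqref{eq:Q}, $q_*(\sigma_*)\le0$. As $q_*(1)=\mu$, we get $\sigma_*<1$, and then $q_*(\sigma_*)=0$.

Now $q_*'=-\frac43\sigma(3-6\sigma+2\sigma^2)$ is negative on $(0,\bar\sigma)$ and positive on $(\bar\sigma,1]$, where $\bar\sigma=(3-\sqrt3)/2>\frac12$. If $\sigma_*\le\bar\sigma$, then $q_*>0$ on $(0,\sigma_*)$, and the first equation of \eqref{eq:Q} forces $Q(\sigma_*)>0$. Hence $\sigma_*>\bar\sigma$.
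\end{proof}

\subsection{Seeds and windows}

Fix $\mu$ as in Lemma~\ref{lem:model} and a vector $a_*\ne0$. Besides \eqref{eq:H}, we assume
\begin{equation}\label{eq:a}
|a(t)-a_*|\le|a_*|/10\qquad\text{on }[0,T].
\end{equation}

\begin{defn}
A unit vector $e$ is a \emph{seed} for $X$ on $[0,T]$ if, with $s(T)=1$ and $\kappa=\dot q(T)$,
\[
q(T)=0,\qquad|\kappa|\ge e^{-\ell^2},\qquad
\big|2|\tau|^2\dot s(T)+\kappa\delta^2\big|\le e^{\ell^2}\delta^3,\qquad
\Gamma\sgn G(T)\ge-\delta^6\ \text{ on }[0,T].
\]
\end{defn}

\begin{defn}
A flow on $[0,T]$ has a \emph{window of length} $\Delta\le T$ if there are vectors $e_0,e_1$ and a unit vector $\nu$ with
\[
|g\cdot e_0|\ge\Delta^{-5/2},\qquad|e_0|\le\Delta^{-4},\qquad|e_1|\le\Delta^{-1},\qquad|\nu\cdot a_*|\le|a_*|/10,
\]
such that, with $t=T-\Delta+\Delta\sigma$ and up to errors at most $\Delta^{1/2}$ in $C^1([0,1])$,
\begin{equation}\label{eq:win}
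Fe_0=S\nu,\quad Fe_1=\nu,\quad
\Delta^2(g\cdot e_0)(a\cdot Fe_0)=\mu-SS'',\quad
\Delta^2(g\cdot e_0)(a\cdot Fe_1)=-S'' .
\end{equation}
\end{defn}

\begin{prop}\label{prop:SW}
If $e$ is a seed, then Proposition~\ref{prop:layer} applies with $A=4G(T)/(\mu\kappa^2\delta^4)$, and $X^+$ has a window of length $\delta$.
\end{prop}

\begin{proof}
The lower bound on $\kappa$ gives $(g\cdot e)^{-1}=\cO(1)$. So $a\perp\tau$ at time $T$, and $G(T)^{\pm1}=\cO(1)$. It follows that $A=\cO(\delta^{-4})$ and $A^{-1}=\cO(\delta^4)$. In particular $|A|\le\delta^{-5}$ and $A\Gamma\ge-\delta$.

Put $\lambda=|\tau(T)|$, $\nu=\tau(T)/\lambda$ and $t=T-\delta+\delta\sigma$. All errors below are in $C^1([0,1])$. Taylor's formula gives $q=\kappa\delta(\sigma-1)+\cO(\delta^2)$. Integrating \eqref{eq:amp} backwards from $T$, we get $s=1+\cO(\delta)$ and
\[
|\tau|^2\dot s=\tfrac12\kappa\delta^2\big((\sigma-1)^2-1\big)+\cO(\delta^3)=-\tfrac12\kappa\delta^2S'+\cO(\delta^3).
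\]
Integrating once more,
\[
\Sigma:=A\big(s(t)-s(T-\delta)\big)=\Sigma_0\big(S+\cO(\delta)\big),\qquad
\Sigma_0=-\frac{A\kappa\delta^3}{2\lambda^2}=-\frac{2G(T)}{\mu\lambda^2\kappa\delta}.
\]
Define
\[
e_0=\frac{e^\perp-As(T-\delta)e}{\lambda\Sigma_0},\qquad e_1=\frac e\lambda .
\]
By point 2 of Proposition~\ref{prop:layer}, up to errors $h^{1/3}$,
\[
F^+e_1=\frac\tau\lambda=\nu+\cO(\delta),\qquad
F^+e_0=\frac{Fe^\perp+\Sigma\tau}{\lambda\Sigma_0}=S\nu+\cO(\delta).
\]
Next, $g\cdot e_0=2\lambda(g\cdot e)\kappa^{-1}\delta^{-3}(1+\cO(\delta))$. Therefore
\[
\delta^2(g\cdot e_0)(a^+\cdot F^+e_1)=\frac{2q}{\kappa\delta}+\cO(\delta)=-S''+\cO(\delta).
\]
At time $T$ we have $a\perp\tau$ and $\tau\times Fe^\perp=1$. This gives $(g\cdot e)(a\cdot Fe^\perp)=-G(T)/\lambda^2$. Hence
\[
\delta^2(g\cdot e_0)(a^+\cdot F^+e_0)=-\frac{2G(T)}{\lambda^2\kappa\delta\Sigma_0}-SS''+\cO(\delta)=\mu-SS''+\cO(\delta).
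\]
Since $\cO(\delta)\ll\delta^{1/2}$, \eqref{eq:win} holds. The bounds on $e_0$ and $e_1$ follow from the formulas above. The bound on $\nu$ follows from $\nu\perp a(T)$ and \eqref{eq:a}.
\end{proof}

\begin{prop}\label{prop:WS}
Suppose that $X$ has a window of length $\Delta=e^{-\ell}$. Then $X$ has a seed on $[0,T^+]$ for some $T^+\in(T-\Delta/2,T)$. For this seed and $t_1=T-\Delta+2\Delta^{11/10}$, we have $w_0(t_1)\le\exp(-e^{\ell/20})$.
\end{prop}

\begin{proof}
Put $\sigma_0=\Delta^{1/10}$ and consider $e=e_0+\gamma e_1$ with $|\gamma|\le\Delta^{1/3}$. Then $g\cdot e=(g\cdot e_0)(1+O(\Delta^{3/2}))$. On $[\sigma_0,1]$ we have $S\ge\frac23\Delta^{1/5}\gg|\gamma|$ and $1-\hat\tau\cdot\nu=O(\Delta\sigma_0^{-4})=O(\Delta^{1/2})$. So \eqref{eq:win} gives, in $C^1([\sigma_0,1])$,
\[
R:=|\tau|=S+\gamma+O(\Delta^{1/2}),\qquad
\tilde q:=\Delta^2q=\mu-(S+\gamma)S''+O(\Delta^{1/2}).
\]
The amplitude is positive and solves $(R^2s')'=\tilde qs$. Let $Q=Rs'/s$ and $N=Q+S'$. Then $RQ'=\tilde q-Q^2-R'Q$, and so
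\begin{equation}\label{eq:N}
RN'=\mu+S'N-N^2+O\big(\Delta^{1/2}(1+|N|)\big),\qquad N=R\frac{w'}w+O(\Delta^{1/2}).
\end{equation}

\emph{Growth.} By \eqref{eq:mono}, $N(\sigma_0)\ge-C\Delta^{1/2}$. This is all we need to know about earlier times. By \eqref{eq:N}, $RN'\ge\mu/2$ when $-C\Delta^{1/2}\le N\le\sqrt\mu/2$, and $RN'\le-N^2/2$ when $N\ge3$. Since $\int_{\sigma_0}^{2\sigma_0}d\sigma/R\ge1/(5\sigma_0)$ is large, we obtain
\[
\sqrt\mu/2\le N\le3\qquad\text{on }[2\sigma_0,1].
\]
In particular $w'/w\ge c/R$ there. Hence
\begin{equation}\label{eq:growth}
w|_{2\sigma_0}\le e^{-c/\sigma_0}\,w|_\sigma\qquad\text{for }\sigma\ge\tfrac12 .
\end{equation}

\emph{Choice of the direction.} On $[2\sigma_0,1]$, the difference $z=N-N_*$ solves
\[
Rz'=-(N+N_*-S')z-\gamma N_*'+O(\Delta^{1/2}).
\]
The bracket lies between $\sqrt\mu/2$ and $C$. Also $N_*'\ge0$, and $N_*'\ge c$ on $[\frac14,\frac12]$. Duhamel's formula gives
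\[
z=-\gamma I+O(\Delta^{1/2})\quad\text{on }[\tfrac12,1],\qquad\text{with }I\ge c .
\]
In a fixed neighbourhood of $\sigma_*$, $\tilde q$ has a single zero $\sigma(\gamma)=\sigma_*+O(\Delta^{1/3})$. It is continuous in $\gamma$, and $c\le\tilde q'\le C$ there. As $N_*-S'$ vanishes to second order at $\sigma_*$,
\[
Q(\sigma(\gamma))=-\gamma I+O(\Delta^{1/2}).
\]
At the time corresponding to $\sigma(\gamma)$,
\[
2|\tau|^2\frac{\dot s}{s}+\delta^2\dot q=\frac{2RQ}{\Delta}+\frac{\delta^2\tilde q'}{\Delta^3}.
\]
This continuous function of $\gamma$ has opposite signs at $\gamma=\pm\Delta^{1/3}$. Fix a zero $\gamma$, and let $T^+$ be the corresponding time. We claim that $e/|e|$ is a seed. Since $|e|\le2\Delta^{-4}$, it has $|\kappa|\ge c\Delta^5\ge e^{-\ell^2}$. So the first three conditions hold. The time $t_1$ corresponds to $2\sigma_0$, and \eqref{eq:growth} gives the bound on $w_0(t_1)$.

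\emph{The sign of $\Gamma$.} On $[0,t_1]$, \eqref{eq:mono} and \eqref{eq:interp} give $\Gamma=\cO(\delta^{-1}w_0(t_1))$, which is smaller than $\delta^6$. On $[t_1,T^+]$, before normalizing $e$,
\[
\frac\Gamma s=G+\frac{2Q\,\tau\times\tau'}{\Delta^2R}=G+O(\Delta^{-2}).
\]
By \eqref{eq:a} and the condition on $\nu$, $|\nu\times a|\ge|a_*|/2$. Thus $|G|\ge c\Delta^{-5/2}\sigma_0^2=c\Delta^{-23/10}$ on this interval. So $\Gamma$ has the sign of $G(T^+)$ there.
\end{proof}

\section{The first layers}\label{sec:first}

\subsection{The base flow}

Consider the exact flow of Lemma~\ref{lem:exact}, and put $U=\nabla v$. At $t=0$, the fields $a=\ddot X$ and $\dot a$ are the $L^2$ solutions of
\begin{equation}\label{eq:jets}
\begin{aligned}
\dv a&=\dv(Uv)=-2\det U,&\curl(\varrho a)&=0,\\
\dv\dot a&=3\dv(Ua),&\curl(\varrho\dot a+\varrho U^Ta)&=0 .
\end{aligned}
\end{equation}
This follows by differentiating $\cE(X)=0$ in time. In this subsection everything is evaluated at $t=0$. We write
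\[
a_*=a|_{y=0},\qquad e_*=a_*^\perp/|a_*|,\qquad
\kappa_*=(g\cdot e_*)\,(\dot a\cdot e_*+a\cdot Ue_*)|_{y=0},
\]
so that $\kappa_*=\dot q(0)$ for $e=e_*$.

Let $\mathbb A$ be the algebra of functions with integrable Fourier transform. The operator $\Q$ is bounded on $\mathbb A$. For $f\in\mathbb A$ and $|\xi|=1$, dominated convergence gives
\begin{equation}\label{eq:symbol}
\Q\big(f\cos(\lambda\xi\cdot y)\big)-\xi\,(\xi\cdot f)\cos(\lambda\xi\cdot y)\to0\quad\text{in }\mathbb A,\qquad\lambda\to\infty .
\end{equation}
The same holds with sines. Below, $\chi$ is a cutoff with small support that equals $1$ near the origin.

\begin{lem}\label{lem:baseV}
Let $v\in H^\infty_\sigma$ be nonzero. After a translation, there are regular densities $\varrho$ with $a_*\ne0$ and $\kappa_*\ne0$, such that $\varrho-1$ has arbitrarily small $C^1$ norm and arbitrarily small support around $0$.
\end{lem}

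\begin{proof}
Suppose $\det U\equiv0$. Then $\xi_i\xi_j\widehat{v_iv_j}(\xi)\equiv0$, and letting $\xi\to0$ along rays gives $v=0$. So the open set $\{\det U\ne0\}$ is nonempty. By \eqref{eq:jets}, it contains a point where $\Q(Uv)\ne0$. Move that point to the origin.

Write $1/\varrho=1+r$ and $M=U^T+3U$. By \eqref{eq:jets}, $b=\varrho a$ and $\tilde b=\varrho(\dot a+U^Ta)$ are gradients, and
\[
b=\Q(Uv)-\Q(rb),\qquad\tilde b=\Q(Mb)-\Q\big(r(\tilde b-Mb)\big).
\]
So $b$ and $\tilde b$ depend smoothly on small $r\in\mathbb A$. We need $b\times\tilde b\ne0$ and $b\times\nabla r\neq0$ at the origin.

Suppose that for $r=0$ we have $\tilde b=\varkappa b$ at the origin, with $\varkappa\in\R$. Take the first variation in the direction $\chi\cos(\lambda\xi\cdot y)$. By \eqref{eq:symbol}, as $\lambda\to\infty$ the variations of $b$ and $\tilde b$ at the origin tend to
\[
-(\xi\cdot b)\,\xi\qquad\text{and}\qquad\big((\xi\times b)(\xi\cdot M\xi^\perp)-\xi\cdot\tilde b\big)\,\xi .
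\]
So the variation of $b\times\tilde b$ tends to $-(\xi\times b)^2\,\xi\cdot M\xi^\perp$. The matrix $M(0)$ is nonzero and traceless, so this limit is nonzero for some $\xi$.

In every case, then, there is an arbitrarily small $r$, supported in $\operatorname{supp}\chi$, with $b\times\tilde b\ne0$ and $\nabla r=0$ at the origin. Adding a much smaller multiple of $\chi\,b(0)^\perp\cdot y$ gives the second condition.
\end{proof}

\begin{lem}\label{lem:baseD}
Let $\varrho$ be regular, with $g(0)\ne0$. There is a divergence-free $v\in C_c^\infty$ such that, at the origin,
\[
U=0,\qquad a_*\ne0,\qquad g\cdot e_*>0,\qquad\Omega_*:=e_*\times(\nabla a\,e_*)>0,\qquad\kappa_*<0 .
\]
\end{lem}

\begin{proof}
We first take constant density, so that $\nabla a$ is symmetric. Choose a divergence-free $v\in C_c^\infty$ with $\int v_1^2\ne\int v_2^2$. Far from its support, $a$ is the gradient of a harmonic function. The leading term of that function is a nonzero multiple of $|y|^{-2}\cos(2\vartheta-\vartheta_0)$, where $\vartheta$ is the polar angle. To leading order, $|a|^2$ is a radial function while $a$ is not a radial field. So $a^\perp\cdot\nabla|a|^2\neq0$ at some distant point. Moving that point to the origin, we have $v=0$ near $0$, $a_*\ne0$ and $\Omega_*\ne0$.

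If $\dot a\cdot e_*=0$ at the origin, vary $v$ in the direction
\[
\tilde v=\lambda^{-1}\nabla^\perp\big(\chi\sin(\lambda e_*\cdot y)\big),
\]
with $\operatorname{supp}\chi$ disjoint from $\operatorname{supp}v$. Note that $\nabla\tilde v(0)=0$. By \eqref{eq:jets}, the first variation of $a$ vanishes and that of $\dot a$ is $(1+2\Q)(\nabla a\,\tilde v)$. By \eqref{eq:symbol}, its $e_*$-component at the origin tends to $3\Omega_*\ne0$. So we may assume $\dot a\cdot e_*\ne0$.

A reflection makes $\Omega_*>0$. Replacing $v$ by $-v$ if necessary makes $\dot a\cdot e_*<0$, without changing $a$. A rotation makes $e_*$ point along $g(0)$.

Finally, use the velocity $v(y/\lambda')$ with $\lambda'\to0$. After rescaling, this amounts to solving \eqref{eq:jets} with $v$ fixed and density $\varrho(\lambda'y)$. These densities are uniformly bounded above and below, and converge to a constant in $C^\infty_{\rm loc}$. By the energy estimate and dominated convergence, $a$ and $\dot a$ converge in $L^2$. By interior regularity they converge in $C^\infty_{\rm loc}$. So the strict inequalities persist.
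\end{proof}

\begin{choice}\label{choice}
In (V), take $v=u_0$ and $\varrho$ from Lemma~\ref{lem:baseV}. In (D), take $\varrho=\rho_0$, translated so that $g(0)\ne0$, and $v$ from Lemma~\ref{lem:baseD}. The \emph{base flow} is the corresponding exact flow, on an interval so short that $|a-a_*|\le|a_*|/30$ at $y=0$. We fix $K_0$ so large that $K\le K_0-3$ for this flow. This also fixes $T_0$.
\end{choice}

\subsection{The first seed}

\begin{prop}\label{prop:first}
There is an exact flow $X_0$, with $K(X_0)\le K_0-2$ and $|a-a_*|\le|a_*|/20$ at $y=0$, that has a seed on some interval $[0,T]$, $\delta\le T\le T_0$, for every large $\ell$. In (V), $X_0$ is the base flow and $T=\delta$.
\end{prop}

\begin{proof}
All functions are evaluated at $y=0$. For the base flow and small $T$, let $e$ be the unit vector near $e_*$ with $a(T)\cdot F(T)e=0$. On $[0,2T]$ we have
\[
q=\kappa_*(t-T)(1+O(T)),\qquad\dot q=\kappa_*+O(T),\qquad G=G_*+O(T),
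\]
where $G_*=(g\cdot e_*)|a_*|\ne0$.

\emph{Setting (V).} Take $T=\delta$. Then $s=1+O(\delta)$ and $2|\tau|^2\dot s(T)=2\int_0^\delta qs=-\kappa\delta^2+O(\delta^3)$. Also $\Gamma=G_*+O(\delta)$. So $e$ is a seed.

\emph{Setting (D).} Fix $T$ small. Constants in $O(\cdot)$ are now independent of $T$ and of the parameters $A,\gamma$ below. Let $s$ be the amplitude with $\dot s(0)=1$. Then $\dot s=1+O(T)$. Since $\dot F(0)=0$, on $[0,2T]$ we have
\[
\Gamma=t\,(2\Omega_*+G_*+O(T))\ge0 .
\]
So Proposition~\ref{prop:layer} applies on $[0,2T]$ for any fixed $A>0$. It gives exact flows for which $(F^+,a^+)$ is arbitrarily close in $C^2$ to $(F+As\,\tau\otimes e^\perp,\,a)$.

We study \eqref{eq:amp} for this limiting pair, in the direction $\bar e=e^\perp-\gamma e$, and mark the associated quantities with bars. Put
\[
\Sigma=As-\gamma,\qquad p_\gamma=-\frac{g\cdot\bar e}{g\cdot e}=\gamma+O(1).
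\]
Then $\bar\tau=F(e^\perp+\Sigma e)$ and $|\bar\tau|^2=(1+\Sigma^2)(1+O(t))$. Let $A\to\infty$, with $\gamma$ in a compact set of large positive numbers. Then
\[
\bar q/A\to-p_\gamma sq\qquad\text{in }C^1([0,2T]).
\]
So $\bar q$ has a simple zero $T_\gamma$ near $T$, continuous in $\gamma$, and $T_\gamma\to T$.

Normalize $\bar s$ so that $W=|\bar\tau|^2\dot{\bar s}/A$ equals $1$ at $t=0$. Then
\[
d\bar s=W\,d\mathfrak m,\qquad\dot W=(\bar q/A)\,\bar s,\qquad d\mathfrak m=A|\bar\tau|^{-2}dt .
\]
Changing variables from $t$ to $\Sigma$ shows that $\mathfrak m$ converges to a point mass $\frac\pi2+\arctan\gamma$ at $t=0$. By Gr\"onwall's inequality, $\bar s$ and $W$ stay bounded. Hence, uniformly on $[0,2T]$,
\[
\bar s(t)-\mathfrak m([0,t])\to0,\qquad
W(t)\to W_\gamma(t):=1-p_\gamma\Big(\frac\pi2+\arctan\gamma\Big)\int_0^tsq .
\]
As $\kappa_*<0$, we have $q\ge0$ on $[0,T]$, and $\int_0^Tsq$ is comparable to $T^3$. Choose $\gamma_1<\gamma_2$, both comparable to $T^{-3}$, with $W_{\gamma_1}(T)=\frac12$ and $W_{\gamma_2}(T)=-\frac12$. For $\gamma\in[\gamma_1,\gamma_2]$ and large $A$, we have $|W|\le2$ on $[0,T_\gamma]$. Moreover, $W(T_\gamma)$ has opposite signs at $\gamma_1$ and $\gamma_2$.

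We now check the sign of $\bar\Gamma$. We have $\bar\tau\times\dot{\bar\tau}=-A\dot s+O(t)|\bar\tau|^2$ and $\bar G=-p_\gamma(G\Sigma+O(1))$. Thus $\bar G(T_\gamma)<0$ and
\[
\bar\Gamma=-\frac{2A^2\dot sW}{|\bar\tau|^2}+O(At)-p_\gamma\bar s\,\big(G\Sigma+O(1)\big)\qquad\text{on }[0,T_\gamma].
\]
\begin{itemize}
\item Where $\Sigma\le\gamma$, we have $At\le3\gamma$ and $W\to1$. The first term is negative and of order $A^2$, while the others stay bounded as $A\to\infty$.
\item Where $\Sigma\ge\gamma$, we have $\Sigma\ge At/3$ and $\bar s\ge1$. The last term is at most $-c\gamma At$, which dominates $O(At)$ because $T$ is small. The first term is positive only where $W<0$. There $t$ is bounded below independently of $A$, so that term stays bounded.
\end{itemize}
Hence $\bar\Gamma<0$ on $[0,T_\gamma]$ for all $\gamma\in[\gamma_1,\gamma_2]$, once $A$ is large. Fix such an $A$.

The simple zeros and strict inequalities just obtained are stable under small $C^2$ perturbations of $(F,a)$. So they hold for an exact flow $X_0$ given by Proposition~\ref{prop:layer}, which we now fix. For every small $\delta$, the intermediate value theorem gives $\gamma\in[\gamma_1,\gamma_2]$ such that $2AW+\delta^2\dot{\bar q}\,\bar s=0$ at $T_\gamma$. Then $\bar e/|\bar e|$ is a seed on $[0,T_\gamma]$.
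\end{proof}

\section{Proof of the main Theorem}\label{sec:proof}

We use setting (D) for point 1 and setting (V) for point 2, with the data of Choice~\ref{choice}.

\subsection{The induction}

Let $\ell_0$ be large, $\ell_{n+1}=\ell_n^3$, $\Delta_n=e^{-\ell_n}$ and $h_n=e^{-\ell_n^6}$. For $n\ge1$ we construct exact flows $X_n$ on $[0,T_n]$ that have a window of length $\Delta_n$ and satisfy
\begin{equation}\label{eq:ind}
\|X_n-\id\|_m\le e^{C_m^*\ell_n^2}\qquad\text{for all }m .
\end{equation}
Propositions~\ref{prop:first} and~\ref{prop:SW}, with $\ell=\ell_0$, give $X_1$. Given $X_n$, apply Propositions~\ref{prop:WS} and~\ref{prop:SW} with $\ell=\ell_n$. This gives $X_{n+1}$, with a window of length $e^{-\ell_n^3}=\Delta_{n+1}$. It satisfies \eqref{eq:ind}, because $\ell_n^6=\ell_{n+1}^2$. The increments of $K$ and of $a|_{y=0}$ have arbitrarily small sums. So \eqref{eq:H} and \eqref{eq:a} hold at every step.

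The sequence $(C_m^*)$ does not depend on $n$ or on $k$. For $n\ge1$, the threshold on $\ell$ is therefore a fixed function of $k$. Since $\ell_n\to\infty$, we can use values $k_n\ge2$ with $k_n\to\infty$. We also require $\exp(-e^{\ell_n/20})\le h_n^{k_n+2}$, which is one more such threshold.

Put $t_n=T_n-\Delta_n+2\Delta_n^{11/10}$. Proposition~\ref{prop:WS} and point 3 of Proposition~\ref{prop:layer} give
\begin{equation}\label{eq:conv}
0<t_n<t_{n+1}<T_{n+1}<T_n,\qquad
\|X_{n+1}-X_n\|_{C^4([0,t_n];H^{k_n+1})}\le h_n .
\end{equation}
So $t_n$ and $T_n$ have a common limit $T_*>0$. On compact subintervals of $[0,T_*)$, $X_n-\id$ converges in every $\cX^m$. The limit $X$ is exact. By Lemma~\ref{lem:exact}, it defines a smooth solution of \eqref{eq:euler} on $[0,T_*)$.

\subsection{Finite-time singularity}

Let $x(t)=X(t,0)$. Fix $n$ and write $\Delta=\Delta_n$. Let $I_n$ be the part of the $n$-th window where $\Delta^{1/10}\le\sigma\le2\Delta^{1/10}$. It has length $\Delta^{11/10}$ and ends at $t_n$. By \eqref{eq:conv}, the first two relations of \eqref{eq:win} hold for $X$ on $I_n$, with errors $2\Delta^{1/2}$. Since $\omega\circ X=\{\dot X_i,X_i\}$ and $\det F=1$,
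\[
\omega(t,x(t))\,(Fe_0\times Fe_1)=\dot Fe_0\cdot Fe_1-\dot Fe_1\cdot Fe_0=\Delta^{-1}\big(S'+O(\Delta^{1/2})\big).
\]
On $I_n$ we have $|Fe_0\times Fe_1|\le C\Delta^{1/2}$ and $S'\ge\Delta^{1/10}$. Also $\nabla\log\rho(t,x(t))\cdot Fe_0=g\cdot e_0$, with $|Fe_0|\le C$. Therefore
\[
\int_{I_n}|\omega(t,x(t))|\,dt\ge c\Delta_n^{-3/10},\qquad
\int_{I_n}|\nabla\rho(t,x(t))|\,dt\ge c\Delta_n^{-7/5}.
\]
Letting $n\to\infty$ proves \eqref{eq:blow}.

\subsection{The initial data}

In (D), $X(0)=\id$. So the initial density is exactly $\rho_0$, and $u_0=\dot X(0)\in H^\infty_\sigma$. This proves point 1.

In (V), the initial velocity is exactly $u_0$, and $T_*<T_1=\Delta_1$. The initial density is $\rho_0=\varrho\circ X(0)^{-1}$. By point 2 of Proposition~\ref{prop:layer} and \eqref{eq:conv},
\[
|X(0)-\id|\le2h_0^{1/2},\qquad|\nabla X(0)|\le2\Delta_1^{-7}.
\]
As $X(0)$ preserves area, its inverse satisfies the same bounds. By interpolation,
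\[
\|\rho_0-\varrho\|_{C^\alpha}\le Ch_0^{(1-\alpha)/2}\Delta_1^{-7\alpha}
=C\exp\big(-\tfrac{1-\alpha}2\ell_0^6+7\alpha\ell_0^3\big).
\]
The support of $\rho_0-1$ lies within $2h_0^{1/2}$ of that of $\varrho-1$. Choose first $\varrho-1$ small in norm and in support, using Lemma~\ref{lem:baseV}, and then $\ell_0$ large. This proves point 2. \qed

\end{document}
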